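\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Ovir}{\mathcal{O}_{\rm virt}}
\newcommand{\Ohat}{\widehat{\mathcal{O}}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\qm}{{\rm qm}}

\begin{document}

\title{Vertex functions of symplectic resolutions and stable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Okounkov's vertex function of the Higgs branch of a good
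gauge theory is a K-theoretic count of stable maps, twisted by an
explicit line bundle. The same holds for the quasimap invariants in all
genera, with no mirror map. The formula defines a vertex function for
every polarized symplectic resolution, and we obtain its $q$-difference
equation as a product of wall-crossing operators.
\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex symplectic variety with a projective
morphism to an affine variety $X_0$. Suppose that this morphism is
equivariant for a torus $\TT$ which scales the symplectic form and has
finitely many fixed points in $X_0$. We fix a {\em polarization}, i.e.,
a class $T^{1/2}\in K_\TT(X)$ such that
\[
TX=T^{1/2}+\hbar^{-1}(T^{1/2})^\vee ,
\]
where $\hbar$ is the weight of the symplectic form. Examples are the
Nakajima quiver varieties and the cotangent bundles of flag manifolds of
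any type. For $d\in H_2(X;\ZZ)/{\rm torsion}$ put
\[
\lambda:=\det T^{1/2},\qquad
\kappa(d):=\langle c_1(\lambda),d\rangle,\qquad
k(d):=\lfloor \kappa(d)/2\rfloor+1 .
\]
We write $d>0$ if $d$ is effective and non-zero. Series in the monomials
$z^d$ are completed with respect to the degree of an ample line bundle.
Euler characteristics are defined by localization. Identities between
rational functions of the variable $q$ below are understood in
topological equivariant K-theory over the fraction field of
$K_\TT(pt)$.

The K-theoretic curve counts of Okounkov \cite{Ok} use quasimaps, so
they require a presentation of $X$ as a GIT quotient. This raises two
problems: to express the counts in terms of $X$ itself, and to define
them when no presentation is available (see \cite{Liu} and
\cite[Section 3.5.4]{Ag}). The stable map invariants of Givental and
Y. P. Lee \cite{Gi1,Lee} are intrinsic, but they differ from
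Okounkov's. We will show that for good presentations the difference is
accounted for by a divisor supported on the curves with rational tails.

\subsection{Rational tails and the vertex function}

Let $X_{g,n,d}$ be the moduli stack of $n$-pointed stable maps of genus
$g$ and degree $d$, where $(g,n)\neq(0,0)$. It carries the virtual
structure sheaf $\Ovir$, the cotangent lines $L_i$, and the proper
evaluation maps $\ev_i$. Denote by $\pi$ the universal curve and by $f$
the universal map. Put
\begin{equation}\label{det}
\cD:=(-1)^{\kappa(d)}\det\big(R\pi_*f^*T^{1/2}\big)^{-1}.
\end{equation}
Up to the sign, this is a level structure in the sense of Ruan and Zhang
\cite{RZ}.

Following Costello \cite{Co}, let $\fM_{g,n,d}$ be the smooth Artin
stack of prestable curves whose components are labelled by effective
degrees with sum $d$, such that the components of degree $0$ are stable.
A {\em tail} is a connected subcurve of genus $0$ without marked points
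which meets the rest of the curve in exactly one node. The curves having
a tail of total degree $\beta$ form a reduced normal crossing divisor
$D_\beta\subset\fM_{g,n,d}$. Pulling back the corresponding line bundles
to $X_{g,n,d}$, we define
\[
\Ohat:=\Ovir\otimes\cD\otimes\cO\Big(-\sum_{\beta>0}k(\beta)D_\beta\Big).
\]
We call the following series the {\em vertex function} of $X$:
\begin{equation}\label{vertex}
V(z,q):=1+\sum_{d>0}z^dV_d(q),\qquad
V_d(q):=\lambda\cdot\ev_{1*}\left(\Ohat\otimes
\frac{(qL_1)^{k(d)}}{(1-q)(1-qL_1)}\right),
\end{equation}
where the pushforward is from $X_{0,1,d}$. Each $V_d$ is a rational
function of $q$.

\subsection{Comparison with quasimaps}

Let $G$ be a connected reductive group with Lie algebra $\mathfrak g$,
let $N$ be a representation of $G\times\TT$, and let
$W\subset N\oplus\hbar^{-1}N^*$ be the zero scheme of the moment map of
$G$. Suppose that $X=W/\!\!/_\theta\, G$ for a character $\theta$ such
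that $G$ acts freely on the semistable locus, that
$X_0=\operatorname{Spec}\CC[W]^G$, and that $T^{1/2}=N-\mathfrak g$. We
refer to these data as a {\em presentation} of $X$. For a cocharacter
$\sigma$ of $G$ put
\[
\Delta(\sigma):=\frac12\sum_{w}|\langle w,\sigma\rangle|
-\sum_{\alpha>0}|\langle\alpha,\sigma\rangle|,
\]
where $w$ runs over the weights of $N$ with multiplicity and $\alpha$
over the positive roots. Following Gaiotto and Witten \cite{GW}, we say
that the presentation is {\em good} if $\Delta(\sigma)\geq1$ for all
$\sigma\neq0$. We include in this definition the requirement that $W$ be
reduced and irreducible of codimension $\dim G$.

For quivers the last requirement is automatic. A quiver presentation is
good if and only if the framed preprojective algebra has a simple
representation of the given dimension (see Section \ref{quivers}). This
covers all non-empty Nakajima varieties of dominant weight which are of
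finite type, or of affine type and level at least $2$. In particular, it
covers the cotangent bundles of the full flag manifolds of type $A$ and
the moduli spaces of framed sheaves of rank at least $2$ on $\PP^2$.

Let $Q_{g,n,d}$ be the moduli stack of stable ($\epsilon=0+$) quasimaps
to $[W/G]$ (see \cite{CKM}). Let $QM_d$ be the moduli space of quasimaps
from a parametrized $\PP^1$ with no base point at $\infty$. Formula
\eqref{det} defines $\cD$ on both. The group $\CC^*$ acts on $\PP^1$,
and we denote by $q$ the weight of the cotangent line at $0$. Using
$\CC^*$-localization put
\[
V^\qm(z,q)=\sum_dz^dV_d^\qm(q):=
\sum_d z^d\,\lambda\cdot\ev_{\infty*}\big(QM_d;\ \Ovir\otimes\cD\big).
\]
On a chain of rational curves with two marked ends, Serre duality shows
that $\Ovir\otimes\lambda\cD$ differs from the symmetrized virtual
structure sheaf of \cite{Ok} only by a sign and a power of
$\hbar^{1/2}$. Thus, up to a constant factor, $V^\qm$ turns into
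Okounkov's vertex function under
$z^d\mapsto(-\hbar^{-1/2})^{\kappa(d)}z^d$.

The degree of a quasimap is a linear function on the characters of $G$.
In the next theorem the degree of a stable map is recorded in the same
way.

\begin{theorem}\label{t1}
Suppose that $X$ has a good presentation.

a) The two vertex functions are equal: $V^\qm(z,q)=V(z,q)$.

b) If $2g-2+n\geq0$, $d\neq0$, $E_i\in K_\TT(X)$, and $a_i\in\ZZ$, then
\[
\chi\Big(Q_{g,n,d};\ \Ovir\otimes\cD\otimes\prod_{i=1}^n\ev_i^*(E_i)L_i^{a_i}\Big)=
\chi\Big(X_{g,n,d};\ \Ohat\otimes\prod_{i=1}^n\ev_i^*(E_i)L_i^{a_i}\Big).
\]
\end{theorem}

The capping and gluing operators of \cite{Ok} are computed on
$Q_{0,2,d}$, and the quantum product of \cite{PSZ} on $Q_{0,2,d}$ and
$Q_{0,3,d}$. We get the following corollary, in which the twist is
always taken to be $\cD$.

\begin{corollary}
The vertex function, the capping and gluing operators, the quantum
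difference equation, and the quantum product of a good presentation are
specializations of series that depend only on the polarized
$\TT$-variety $X$.
\end{corollary}

Some hypothesis on the presentation is necessary. If $G=\CC^*$ and
$N=\CC$, then $X$ is a point and $V=1$, while $V^\qm$ is a non-trivial
$q$-binomial series. Here the minimum of $\Delta$ is $1/2$. The same
minimum occurs for the ADHM presentation of the Hilbert scheme of points
in $\CC^2$, so Theorem \ref{t1} does not apply to it.

The closest earlier result is the wall-crossing formula of Zhang and
Zhou \cite{ZZ} (see also \cite{CK,TY}), on which our proof relies. It
expresses the quasimap invariants through stable maps with arbitrarily
many additional marked points. The insertion at these points, called the
mirror map, is extracted from $V^\qm$. Therefore the formula neither
determines $V^\qm$ nor makes sense without a presentation. We identify
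the mirror map in terms of $X$, and we sum the contributions of the
additional points to a line bundle. The relation with stable maps was
also studied by Givental and Yan \cite{GY} for Grassmannians and by Liu
\cite{Liu}. Liu proposed a twist which has the expected behavior for
projective spaces but not for flag manifolds, and suggested that a
further twist is needed.

\subsection{The quantum difference equation}

Now let $X$ be arbitrary. A K-theory class $A$ on $X_{0,2,d}$ defines an
operator on $K_\TT(X)$,
\[
[A]_d(E):=\lambda\cdot\ev_{1*}\big(\Ohat\otimes A\otimes\ev_2^*E\big).
\]
For $0<\beta<d$ let $C_\beta\subset\fM_{0,2,d}$ be the divisor of curves
with a node that separates the marked points and has degree $\beta$ on
the side of the second one. Put
\[
x_\beta:=\cO(-C_\beta)\quad(0<\beta<d),\qquad x_d:=qL_1 .
\]
For $s\in H^2(X;\RR)$ we define
\begin{align*}
\Psi_s(z,q)&:=1+\sum_{d>0}z^d
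\Big[\frac{1}{1-qL_1}\prod_{0<\beta\leq d}
x_\beta^{\lfloor\langle s,\beta\rangle\rfloor+1}\Big]_d ,\\
B_s(z,q)&:=1+\sum_{d>0,\ \langle s,d\rangle\in\ZZ}z^d
\Big[\prod_{0<\beta\leq d}x_\beta^{\lceil\langle s,\beta\rangle\rceil}\Big]_d .
\end{align*}
Note that $B_s=1$ unless $s$ lies on a {\em wall}
$\langle s,d\rangle\in\ZZ$. It is a series in the monomials
$z^dq^{\langle s,d\rangle}$, whose coefficients are independent of $q$
and act on the integral, non-localized K-theory. Modulo the monomials
$z^d$ of large degree only a locally finite set of walls contributes. If
$P$ is a $\TT$-equivariant line bundle, then we use the same letter for
$c_1(P)$ and for the operator of multiplication by $P$, and we write
$zq^P$ for the substitution $z^d\mapsto q^{\langle P,d\rangle}z^d$.

\begin{theorem}\label{t2}
The following statements hold for every polarized $X$.

a) If $P$ is ample, then
\[
P\,\Psi_s(z,q)=\Psi_s(zq^P,q)\,P\prod_{0<t\leq1}B_{s+tP}(z,q),
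\]
where $t$ increases from right to left.

b) We have $B_{s+P}(z,q)=P^{-1}B_s(zq^P,q)P$ for every $P$. The product
of the operators $B_s^{\pm1}$ along a generic closed path in
$H^2(X;\RR)$, taken from right to left, is the identity. Here the
exponent is $+1$ if the wall is crossed in the direction of increasing
$\langle s,d\rangle$.

c) The vertex function is $V=\Psi_{c_1(\lambda)/2}(1)$.

d) Replacing $T^{1/2}$ by $T^{1/2}+E-\hbar^{-1}E^\vee$ multiplies $V_d$
by $(q\hbar)^{\langle c_1(E),d\rangle}$. If $\kappa$ takes only even
values, then $V$ is self-dual:
$V_d(q^{-1})^\vee=(q\hbar)^{-\kappa(d)}V_d(q)$.
\end{theorem}

For Nakajima varieties, a factorization of the quantum difference
equation along a periodic arrangement of walls was discovered by
Okounkov and Smirnov \cite{OS}, who constructed the factors from quantum
groups. The existence of a $q$-difference structure in the quantum
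K-theory of stable maps is due to Givental and Tonita \cite{GT}. Our
proof of Theorem \ref{t2} is independent of both works and uses the
divisor relations of Lee and Pandharipande \cite{LP}. We do not compare
the individual factors $B_s$ with those of \cite{OS}, and we do not
address their rationality in $z$.

\subsection{Example: $X=T^*\PP^1$}

Here $G=\CC^*$, $N=\CC^2$, $T^{1/2}=T\PP^1$, and $k(d)=d+1$. The stack
$X_{0,1,1}$ is the zero section and $\Ovir=1-\hbar$. At a fixed point
where $T\PP^1$ has weight $u$ we have $L_1=u^{-1}$ and $\lambda\cD=u$.
Formula \eqref{vertex} gives
\[
V_1=\frac{(1-\hbar)(1-\hbar u)\,u\,(q/u)^2}{(1-q)(1-q/u)}
=\prod_{w\in\{1,u\}}\frac qw\cdot\frac{1-\hbar w}{1-q/w},
\]
which is the first coefficient of the $q$-hypergeometric series $V^\qm$.
The tails first appear when $n=2$. Both $X_{0,2,1}$ and $Q_{0,2,1}$ are
$\PP^1\times\PP^1$, with $\Ovir=1-\hbar$. The line bundle $\cD$ is
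trivial on the former and is $\cO(-2,-2)$ on the latter. Since $D_1$ is
the diagonal, the factor $\cO(-2D_1)$ in $\Ohat$ is exactly the
difference.

\section{Proof of Theorem \ref{t1}}

In Sections \ref{strata} and \ref{points} we trade the twist by the
divisors $D_\beta$ for an explicit insertion $\tau$ at additional marked
points. The estimate of Section \ref{asym} will show that $\tau$ is the
mirror map. Throughout, degrees are linear functions on the characters
of $G$. This does not affect $\Ohat$, because $\lambda$ is induced by a
character.

\subsection{Inclusion--exclusion for tails}\label{strata}

We regard $X_{g,n,d}$ as a quasi-smooth derived stack, so that $\Ovir$
is the class of its structure sheaf (see \cite{STV}). Its pullback along
a gluing morphism of the stacks $\fM$ is the derived fiber product over
$X$ of the moduli stacks of the pieces. Hence relations between perfect
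complexes on $\fM_{g,n,d}$ can be pulled back, and the base change and
K\"unneth formulas hold equivariantly with respect to permutations of
the pieces.

The external power $A^{\boxtimes\ell}$ of a complex is
$S_\ell$-equivariant by the Koszul sign rule. Its class depends only on
the class of $A$, and
\begin{equation}\label{add}
(A+A')^{\boxtimes m}=\sum_{\ell+j=m}
\operatorname{Ind}_{S_\ell\times S_j}^{S_m}
A^{\boxtimes\ell}\boxtimes A'^{\boxtimes j},\qquad
(-1)^{\boxtimes\ell}=(-1)^\ell\operatorname{sgn}.
\end{equation}

Since $(g,n)\neq(0,0)$, two tails are either disjoint or nested. If one
is properly contained in the other, then the part between them has
non-zero degree by stability. In particular, distinct tails of degree
$\beta$ are disjoint. They correspond to the local branches of
$D_\beta$. The curves with $\ell$ distinguished tails of degree $\beta$
are parametrized by the finite unramified morphism
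\[
\nu_\ell:\ Z_\ell:=\big[\big(\fM_{g,n+\ell,d-\ell\beta}\times
(\fM_{0,1,\beta})^\ell\big)/S_\ell\big]\longrightarrow\fM_{g,n,d}.
\]
Let $y_j$ be the product of the two cotangent lines at the $j$-th
distinguished node. For a Laurent polynomial $\varphi$ with integer
coefficients, $\varphi(y)^{\boxtimes\ell}$ denotes the
$S_\ell$-equivariant class $\varphi(y_1)\cdots\varphi(y_\ell)$. Put
\[
\varphi_a(y):=\frac{y^a-1}{1-y},\qquad a\in\ZZ .
\]
The case $a=1$ of the next lemma is the inclusion--exclusion principle
used by Givental in \cite{Gi1}.

\begin{lemma}\label{incl}
For every $a\in\ZZ$ we have
$\cO(-aD_\beta)=\sum_{\ell\geq0}\nu_{\ell*}\big(\varphi_a(y)^{\boxtimes\ell}\big)$.
\end{lemma}

\begin{proof}
Put $I(\varphi):=\sum_\ell\nu_{\ell*}(\varphi(y)^{\boxtimes\ell})$. The
standard resolution
\[
0\to\cO(-D_\beta)\to\cO\to\nu_{1*}\cO\to\nu_{2*}\operatorname{sgn}\to
\nu_{3*}\operatorname{sgn}\to\cdots
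\]
for a normal crossing divisor shows that $\cO(-D_\beta)=I(-1)$. The
pullback of $\cO(-D_\beta)$ to $Z_\ell$ is $y_1\cdots y_\ell$ times the
line bundle $\cO(-D_\beta)$ of the factor $\fM_{g,n+\ell,d-\ell\beta}$.
Let us apply the resolution on this factor. The stratum with $j$ further
tails maps to $Z_{\ell+j}$ by the covering associated with
$S_\ell\times S_j\subset S_{\ell+j}$. The projection formula and
\eqref{add} give
\[
\cO(-D_\beta)\otimes I(\varphi)=I(y\varphi-1).
\]
Since $I(\varphi_0)=\cO$, $y\varphi_a-1=\varphi_{a+1}$, and
$\cO(-D_\beta)$ is invertible, the lemma follows by induction in both
directions.
\end{proof}

Over $Z_\ell$, the complex $R\pi_*f^*T^{1/2}$ is an extension of the
corresponding complex of the main part by the direct sum of the $\ell$
complexes $R\pi_*(f^*T^{1/2}(-p))$ of the tails, where $p$ is the point
of attachment. Each of the latter has rank $\kappa(\beta)$, so $S_\ell$
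acts on the determinant of their sum with an extra factor
$\operatorname{sgn}^{\kappa(\beta)}$. In view of \eqref{add}, the sign
in \eqref{det} gives an $S_\ell$-equivariant identity
\begin{equation}\label{det-split}
\nu_\ell^*\cD=\cD\otimes(\lambda\cD)^{\boxtimes\ell},
\end{equation}
where $\lambda$ is evaluated at the nodes.

\subsection{From tails to marked points}\label{points}

Let $\mathbf t=\sum_{\beta>0}t_\beta(q)z^\beta$ with
$t_\beta\in K_\TT(X)[q,q^{-1}]$. We denote by
$\mathbf t(L)^{\boxtimes\ell}$ the external power of $\mathbf t$ pulled
back at the last $\ell$ marked points, with $q$ replaced by the
cotangent lines. The monomials $z^\beta$ only record a grading.
Following Givental \cite{Gi2}, for $A=\prod_{i=1}^n\ev_i^*(E_i)L_i^{a_i}$
put
\begin{align*}
\langle A\rangle_{g,n}(\mathbf t)&:=\sum_{d,\ell}z^d\,
\chi\Big([X_{g,n+\ell,d}/S_\ell];\ \Ovir\otimes\cD\otimes A\otimes
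\mathbf t(L)^{\boxtimes\ell}\Big),\\
J(\mathbf t,q)&:=1-q+\mathbf t(q)+\sum_{d,\ell}z^d\,\lambda\cdot\ev_{1*}
\Big([X_{0,1+\ell,d}/S_\ell];\
\frac{\Ovir\otimes\cD\otimes\mathbf t(L)^{\boxtimes\ell}}{1-qL_1}\Big).
\end{align*}
The unstable terms are omitted. Let us define
$\tau=\sum_{\beta>0}\tau_\beta z^\beta$ by
\[
\tau_\beta(q):=\lambda\cdot\ev_{1*}\big(X_{0,1,\beta};\
\Ohat\otimes\varphi_{k(\beta)}(qL_1)\big).
\]

\begin{proposition}\label{resum}
For $(g,n)\neq(0,0)$ we have
\[
\langle A\rangle_{g,n}(\tau)=\sum_dz^d\chi\big(X_{g,n,d};\ \Ohat\otimes A\big).
\]
Moreover, $J(\tau,q)=(1-q)V(z,q)$.
\end{proposition}

\begin{proof}
Enumerate the non-zero effective degrees $\beta_1,\beta_2,\dots$ so that
$\langle\theta,\beta_j\rangle$ is non-decreasing. Put
$\tau^{>j}:=\sum_{i>j}\tau_{\beta_i}z^{\beta_i}$ and
\[
F_j:=\sum_{d,\ell}z^d\,\chi\Big([X_{g,n+\ell,d}/S_\ell];\
\Ovir\otimes\cD\otimes\cO\Big(-\sum_{i\leq j}k(\beta_i)D_{\beta_i}\Big)
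\otimes A\otimes\tau^{>j}(L)^{\boxtimes\ell}\Big).
\]
Then $F_0$ is the LHS of the first identity, and $F_j$ converges to its
RHS as $j\to\infty$. Let us check that $F_j=F_{j-1}$.

We expand $\cO(-k(\beta_j)D_{\beta_j})$ by Lemma \ref{incl} and consider
the term with $m$ distinguished tails of degree $\beta_j$. If $i<j$, a
tail of degree $\beta_i$ cannot contain a distinguished one, since this
would force $\langle\theta,\beta_i\rangle>\langle\theta,\beta_j\rangle$.
Therefore $D_{\beta_i}$ pulls back to the sum of the divisors
$D_{\beta_i}$ of the $m+1$ factors. By stability, every tail of a curve
in $X_{0,1,\beta_j}$ has degree $\beta_i$ with $i<j$. Together with
\eqref{det-split}, this shows that each distinguished tail carries the
class
\[
\lambda\,\Ohat\otimes\varphi_{k(\beta_j)}(L'L_1),
\]
where $L'$ is the cotangent line to the main part at the node. All other
insertions are pulled back from the main part. Pushing forward to the
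moduli stack of the main part, we get the insertion
$(z^{\beta_j}\tau_{\beta_j})(L)^{\boxtimes m}$ at the $m$ new marked
points. Summing over $\ell$ and $m$ and using \eqref{add}, we obtain
$F_{j-1}$.

The same argument applies to the pushforward by $\ev_1$. For
$(g,n)=(0,1)$ it gives
\[
J(\tau,q)=1-q+\tau(q)+\sum_{d>0}z^d\,\lambda\cdot
\ev_{1*}\Big(\frac{\Ohat}{1-qL_1}\Big).
\]
It remains to note that $\varphi_a(y)+1/(1-y)=y^a/(1-y)$.
\end{proof}

\subsection{Asymptotics at $q=0$ and $q=\infty$}\label{asym}

Let $\cK_-$ be the space of K-theory valued rational functions of $q$
which are regular at $0$ and vanish at $\infty$. Every rational function
$h$ is uniquely the sum of a Laurent polynomial $[h]_+$ and an element
of $\cK_-$. Expanding $1/(1-qL_1)$ at $0$ and at $\infty$, we see that
\begin{equation}\label{V-bound}
(1-q)V_d\in q^{k(d)}\cK_- .
\end{equation}
The corresponding estimate for quasimaps is of the same kind as the one
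behind the large framing vanishing in \cite{Ok}.

\begin{lemma}\label{bound}
If the presentation is good and $d\neq0$, then
$(1-q)V^\qm_d\in q^{k(d)}\cK_-$.
\end{lemma}

\begin{proof}
Let $F$ be a connected component of the $\CC^*$-fixed locus in $QM_d$.
Its contribution to $V_d^\qm$ is the pushforward to $X$ of its virtual
structure sheaf multiplied by
\begin{equation}\label{integrand}
\lambda\cD\big/\Lambda_{-1}(N_{\rm virt}^\vee),
\end{equation}
where $N_{\rm virt}$ is the moving part of
$R\pi_*\big(f^*(T^{1/2}+\hbar^{-1}(T^{1/2})^\vee)(-\infty)\big)$.

Since $G$ acts freely on the semistable locus, the universal $G$-bundle
on $F\times\PP^1$ is $\CC^*$-equivariant, with trivial action over
$\infty$. The action over $0$ is given by a cocharacter of $G$, whose
conjugacy class is constant on $F$. We denote it by $-\sigma$. It
determines $d$, so $\sigma\neq0$. Let us write
$f^*T^{1/2}|_0=\sum_jE_jq^{-j}$, where $E_j$ is a virtual bundle on $F$
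of rank $e_j$. Then
\[
\sum_jje_j=\kappa(d),\qquad\sum_j|j|e_j=2\Delta(\sigma).
\]
Localization on $\PP^1$ gives
\[
R\pi_*\big(f^*T^{1/2}(-\infty)\big)=\sum_jE_j\,\frac{q^{-j}-1}{1-q},
\]
and similarly for the dual class. Thus $E_j$ contributes
$e_jj(j+1)/2$ to the $q$-weight of $\lambda\cD$, while its contribution
to $N_{\rm virt}$ is
\[
E_j\sum_{i=1}^{j}q^{-i}-\hbar^{-1}E_j^\vee\sum_{i=1}^{j-1}q^{i}\quad(j>0),
\qquad
\hbar^{-1}E_j^\vee\sum_{i=1}^{|j|}q^{-i}-E_j\sum_{i=1}^{|j|-1}q^{i}\quad(j<0).
\]
If $E$ has rank $e$ and $i>0$, then $1/\Lambda_{-1}(E^\vee q^{i})$ has
order $0$ at $q=0$ and degree $-ie$ at $q=\infty$, whereas
$1/\Lambda_{-1}(E^\vee q^{-i})$ has order $ie$ and degree $0$. Hence for
$j>0$ the class $E_j$ adds $je_j$ to the order of \eqref{integrand} and
nothing to its degree. For $j<0$ it adds nothing to the order and $je_j$
to the degree. The order and the degree of \eqref{integrand} are
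therefore the integers
\[
\sum_{j>0}je_j=\frac{\kappa(d)}2+\Delta(\sigma),\qquad
\sum_{j<0}je_j=\frac{\kappa(d)}2-\Delta(\sigma).
\]
Since $\Delta(\sigma)\geq1$, the first is at least $k(d)$ and the second
is at most $k(d)-2$. These bounds are preserved by the pushforward,
which proves the lemma.
\end{proof}

\subsection{The mirror map}

We need the following form of the wall-crossing formula (see
\cite[Theorem 1.3, Corollary 1.4, and Theorem 1.5]{ZZ}).

\begin{theorem}[Zhang--Zhou]\label{zz}
Suppose that $X$ has a presentation in which $W$ is a reduced and
irreducible complete intersection. Put
$\tau^\qm:=[(1-q)(V^\qm-1)]_+$. Then $J(\tau^\qm,q)=(1-q)V^\qm$, and for
$2g-2+n\geq0$ we have
\[
\sum_dz^d\chi\big(Q_{g,n,d};\ \Ovir\otimes\cD\otimes A\big)
=\langle A\rangle_{g,n}(\tau^\qm).
\]
\end{theorem}

The results of \cite{ZZ} include the torus-equivariant theories, twisted
by multiplicative classes or by determinants. Since the sign in
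\eqref{det} matters when marked points are permuted, let us explain how
our normalization is obtained. We start with the twist by
\[
\mathcal S:=\sum_{i\geq0}\xi^i\operatorname{Sym}^i\big(R\pi_*f^*T^{1/2}\big),
\]
where $\xi$ is a formal equivariant parameter. This twist involves no
choice of sign, and the factor $\lambda$ is replaced by
$\Lambda_{-\xi}(T^{1/2})$. After localization $\mathcal S$ is rational
in $\xi$, and
\[
(-\xi)^{(1-g)\dim X/2}\,\xi^{\kappa(d)}\,\mathcal S\longrightarrow\cD
\qquad(\xi\to\infty).
\]
In each degree, the $\mathcal S$-twisted series $(1-q)V^\qm$ is a
rational function. Its denominator is a polynomial in $q$ times factors
of the form $1-c\,\xi q^j$. The mirror map is obtained by subtracting
the principal parts at the roots of that polynomial, so its denominator
contains only factors of the second kind. Therefore the twisted formulas
are identities between rational functions of $\xi$, which we may expand
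at $\xi=\infty$. After the substitution $z^d\mapsto\xi^{\kappa(d)}z^d$,
the mirror map expands in non-negative powers of $\xi^{-1}$. Its
coefficients are Laurent polynomials in $q$ and its constant term is
$\tau^\qm$. The leading terms of the identities give Theorem \ref{zz}.

\begin{proof}[Proof of Theorem \ref{t1}]
By Proposition \ref{resum} and Theorem \ref{zz}, it is enough to prove
that $\tau^\qm=\tau$. Suppose that the coefficients of $z^\beta$ agree
whenever $\langle\theta,\beta\rangle<\langle\theta,d\rangle$. Since
$X_{0,2,0}$ is empty, the coefficient of $z^d$ in $J(\mathbf t,q)$ is
$t_d(q)$ plus an expression which involves only such $t_\beta$.
Therefore
\[
\tau^\qm_d-\tau_d=(1-q)\big(V_d^\qm-V_d\big).
\]
The LHS is a Laurent polynomial. By \eqref{V-bound} and Lemma
\ref{bound}, the RHS belongs to $q^{k(d)}\cK_-$. This space contains no
non-zero Laurent polynomials, so both sides vanish.
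\end{proof}

\subsection{Good quivers}\label{quivers}

Let us justify the examples in the introduction (cf. \cite{Na}).
Consider a quiver with Cartan matrix $C$, dimension vector $v$, and
framing $w$. Following Crawley-Boevey \cite{CB}, we replace the framing
by an extra vertex. Put $\widehat v=(v,1)$ and denote by $(\ ,\ )$ the
symmetric Euler form of the extended quiver. A cocharacter $\sigma$
grades the spaces at the vertices, the extra one having weight $0$. Let
$\gamma_m$ be the dimension vector of the part of weight greater than
$m$. Counting the half-integers between two weights, we get
\[
2\Delta(\sigma)=-\sum_{m\in\frac12+\ZZ}(\gamma_m,\widehat v-\gamma_m).
\]
Thus $\Delta(\sigma)\geq1$ for all $\sigma\neq0$ if and only if
$(\gamma,\widehat v-\gamma)\leq-2$ for all $0<\gamma<\widehat v$. By
\cite[Theorem 1.2 and Corollary 5.7]{CB}, this is equivalent to the
existence of a simple representation of the preprojective algebra of
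dimension $\widehat v$, and it implies that $W$ is a reduced and
irreducible complete intersection.

By symmetry we may assume that $\gamma$ vanishes at the extra vertex.
Then
\[
-(\gamma,\widehat v-\gamma)=(\gamma,\gamma)+\gamma\cdot(w-Cv).
\]
Suppose that $w-Cv$ is dominant. In finite or affine type the first
summand is at least $2$, unless $\gamma$ is an imaginary root. In that
case the second summand is a positive multiple of the level.

\section{Proof of Theorem \ref{t2}}

In this section $X$ is arbitrary and the degrees belong to
$H_2(X;\ZZ)/{\rm torsion}$.

\subsection{Divisor relations}

On the universal curve over $\fM_{0,2,d}$, let $p_1$ and $p_2$ be the
marked points, let $Y'_\beta$ be the divisor swept out by the tails of
degree $\beta$, and let $Y_\beta$ be the divisor over $C_\beta$ swept
out by the side containing $p_2$. Every node cuts off a subcurve not
containing $p_1$. The branch of $Y_\beta$ or $Y_\beta'$ corresponding to
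a node has degree $-1$ on this subcurve and degree $0$ on the subcurves
cut off by all other nodes. It follows that the line bundles
\[
\cO\Big(p_1-\sum_\beta Y_\beta\Big)\quad\text{and}\quad
\cO\Big(\langle P,d\rangle p_1-\sum_\beta\langle P,\beta\rangle(Y_\beta+Y'_\beta)\Big)
\]
have the same multidegrees as $\cO(p_2)$ and $f^*P$ respectively. In
genus $0$, a line bundle of multidegree $0$ is pulled back from the
base. Comparing the restrictions to $p_1$ and $p_2$, we get the
relations of \cite{LP} as isomorphisms of equivariant line bundles:
\begin{equation}\label{LP}
\prod_{0<\beta\leq d}x_\beta=qL_2^{-1},\qquad
\prod_{0<\beta\leq d}x_\beta^{\langle P,\beta\rangle}
=q^{\langle P,d\rangle}\ev_1^*P^{-1}\otimes\ev_2^*P .
\end{equation}
The second relation implies that
\begin{equation}\label{period}
\Psi_{s+P}(z,q)=P^{-1}\Psi_s(zq^P,q)P,\qquad
B_{s+P}(z,q)=P^{-1}B_s(zq^P,q)P .
\end{equation}

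\subsection{Crossing a wall}

For an integer valued function $m$ of the degree put
\[
x^m:=\prod_{0<\beta\leq d}x_\beta^{m(\beta)},\qquad
\Psi^m:=1+\sum_{d>0}z^d\Big[\frac{x^m}{1-x_d}\Big]_d .
\]

\begin{lemma}\label{wall}
Let $m_-(\beta)=\lceil\langle s,\beta\rangle\rceil$ and
$m_+(\beta)=\lfloor\langle s,\beta\rangle\rfloor+1$. Then
$\Psi^{m_-}=\Psi^{m_+}B_s$.
\end{lemma}

\begin{proof}
By stability, the nodes separating $p_1$ from $p_2$ cut off distinct
degrees. Hence $C_\gamma\cong\fM_{0,2,d-\gamma}\times\fM_{0,2,\gamma}$.
Every tail lies on one of the two sides. Together with the splitting of
$\cD$ at the node, this gives
\begin{equation}\label{glue}
[(1-x_\gamma)A]_d=[A']_{d-\gamma}\,[A'']_\gamma
\quad\text{if}\quad A|_{C_\gamma}=A'\boxtimes A''.
\end{equation}
We mark the classes on the two factors by $'$ and $''$. The restriction
of $x_\beta$ to $C_\gamma$ is $x''_\beta$ if $\beta<\gamma$, it is
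$x'_{\beta-\gamma}$ if $\beta>\gamma$, and it is trivial if $\beta$ and
$\gamma$ are not comparable. By the first relation in \eqref{LP},
\[
x_\gamma|_{C_\gamma}=L_2'L_1''=x''_\gamma\prod_{0<\beta\leq d-\gamma}(x'_\beta)^{-1}.
\]
Therefore, for every function $m$,
\begin{equation}\label{restr}
x^m|_{C_\gamma}=\prod_{0<\beta\leq d-\gamma}(x'_\beta)^{m(\beta+\gamma)-m(\gamma)}
\ \boxtimes\prod_{0<\beta\leq\gamma}(x''_\beta)^{m(\beta)} .
\end{equation}

The difference $m_+-m_-$ is the indicator function of the set $\Gamma$
of those $0<\gamma\leq d$ for which $\langle s,\gamma\rangle\in\ZZ$.
Choose a total order $\succ$ on $\Gamma$ that refines $>$. Then
\[
\frac{x^{m_-}-x^{m_+}}{1-x_d}=\sum_{\gamma\in\Gamma}
\frac{1-x_\gamma}{1-x_d}\ x^{m_-}\prod_{\beta\in\Gamma,\ \beta\succ\gamma}x_\beta .
\]
The term with $\gamma=d$, if present, gives the coefficient of $z^d$ in
$B_s$. In a term with $\gamma<d$, the exponent of $x_\beta$ in the
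monomial is $m_-(\beta)$ for $\beta\leq\gamma$ and $m_+(\beta)$ for
$\beta>\gamma$. Since $m_+(\beta+\gamma)-m_-(\gamma)=m_+(\beta)$,
formulas \eqref{glue} and \eqref{restr} turn this term into
\[
\Big[\frac{x^{m_+}}{1-qL_1}\Big]_{d-\gamma}\,[x^{m_-}]_\gamma .
\]
The sum of all terms is the coefficient of $z^d$ in $\Psi^{m_+}(B_s-1)$.
\end{proof}

\begin{proof}[Proof of parts a) and b) of Theorem \ref{t2}]
We work modulo the monomials $z^d$ of large degree. Let $P$ be ample,
and let $m_\pm$ be the functions of Lemma \ref{wall} at a point $s'$.
Then $\Psi^{m_+}=\Psi_{s'}$ and $\Psi^{m_-}=\Psi_{s'-\epsilon P}$ for
small $\epsilon>0$. The function $t\mapsto\Psi_{s+tP}$ is piecewise
constant and right-continuous, so the lemma gives
\[
\Psi_s=\Psi_{s+P}\prod_{0<t\leq1}B_{s+tP}.
\]
Together with \eqref{period}, this proves a) and the first statement of
b).

A generic path meets the walls at points $s'$ for which all relevant
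degrees with $\langle s',d\rangle\in\ZZ$ are positive multiples of each
other. The values of $\Psi$ on the two sides of such a point are
$\Psi^{m_-}$ and $\Psi^{m_+}$. Hence the product along a path from $s_0$
to $s_1$ is $\Psi_{s_1}^{-1}\Psi_{s_0}$, which is the identity if the
path is closed.
\end{proof}

\subsection{The string equation}

Let us prove part c). Forgetting the second marked point identifies
$X_{0,2,d}$ with the universal curve $\pi$ over $X_{0,1,d}$. The classes
$\Ovir$ and $\cD$ are pulled back, and the divisor $D_d$ is the section
$p_1$. We have
\[
\pi^*L_1=L_1\otimes\cO(-D_d),\qquad
\pi^*D_\beta=D_\beta+C_\beta\quad(0<\beta<d).
\]
Therefore $\pi^*\big(\Ohat\otimes(qL_1)^{k(d)}\big)=\Ohat\otimes x^k$.
For $a\geq0$ the pushforward of $L_1^a=\pi^*L_1^a\otimes\cO(ap_1)$ is
$1+L_1+\cdots+L_1^a$, so
\[
\pi_*\Big(\frac1{1-qL_1}\Big)=\frac1{(1-q)(1-qL_1)} .
\]
The projection formula gives $\Psi^k(1)=V$. It remains to note that
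$\Psi^k=\Psi_{c_1(\lambda)/2}$. \qed

\subsection{Self-duality}

Let us prove part d). We work on $X_{0,1,d}$, where every node cuts off
a tail. Put $Y'=\sum_\beta Y'_\beta$. Comparing multidegrees and
restricting to $p_1$, we get
\[
\omega_\pi(p_1)=\cO(Y'-p_1)\otimes\pi^*L_1^{-1}.
\]
For $E\in K_\TT(X)$ put $\delta(E):=\det R\pi_*(f^*E(-p_1))$ and
$e(\beta):=\langle c_1(E),\beta\rangle$. By Serre duality,
\[
\delta(E^\vee)=\det R\pi_*\big(f^*E(Y'-p_1)\big)\otimes L_1^{-e(d)}.
\]
The complexes $R\pi_*\cO(-p_1)$ and $R\pi_*\cO(Y'-p_1)$ vanish. Hence
the first factor is $\delta(E)$ times the Deligne pairing of
$f^*\det E$ and $\cO(Y')$. Since $f^*\det E$ has degree $e(\beta)$ on a
tail of degree $\beta$, this pairing is
$\cO(\sum_\beta e(\beta)D_\beta)$. We get
\begin{equation}\label{dual-det}
\delta(\hbar^{-1}E^\vee)=\hbar^{e(d)}\,\delta(E)\otimes L_1^{-e(d)}\otimes
\cO\Big(\sum_\beta e(\beta)D_\beta\Big).
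\end{equation}

Let us rewrite \eqref{vertex} as
\[
V_d=(-1)^{\kappa(d)}q^{k(d)}\,
\ev_{1*}\Big(\frac{\Ovir\otimes\mathcal L}{(1-q)(1-qL_1)}\Big),
\]
where
\[
\mathcal L:=\delta(T^{1/2})^{-1}\otimes L_1^{k(d)}\otimes
\cO\Big(-\sum_\beta k(\beta)D_\beta\Big).
\]
Adding $E-\hbar^{-1}E^\vee$ to $T^{1/2}$ replaces $\kappa$ by
$\kappa+2e$ and $k$ by $k+e$. By \eqref{dual-det}, it multiplies
$\mathcal L$ by $\hbar^{e(d)}$. This proves the first statement.

The morphism $\ev_1$ has virtual relative dimension $-2$. Its virtual
relative canonical bundle $K_{\ev}$ is $\delta(TX)^{-1}$ times the
canonical bundle of $\fM_{0,1,d}$. The latter is
$L_1\otimes\cO(-2\sum_\beta D_\beta)$ by the formula of Harris and
Mumford \cite{HM}, whose proof applies to prestable curves. If $\kappa$
is even, then $2k=\kappa+2$, and \eqref{dual-det} with $E=T^{1/2}$ gives
\[
K_{\ev}=\hbar^{-\kappa(d)}\,\mathcal L^2\otimes L_1^{-1}.
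\]
By virtual Serre duality (cf. \cite{FG}), the dual of
$\ev_{1*}(\Ovir\otimes A)$ is
$\ev_{1*}(\Ovir\otimes A^\vee\otimes K_{\ev})$. Therefore
\[
V_d(q^{-1})^\vee=q^{-k(d)}\ev_{1*}
\Big(\frac{\Ovir\otimes\mathcal L^{-1}\otimes K_{\ev}\otimes q^2L_1}{(1-q)(1-qL_1)}\Big)
=\hbar^{-\kappa(d)}q^{2-2k(d)}V_d(q).
\]
Since $2-2k(d)=-\kappa(d)$, this is the required identity. \qed

\end{document}
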